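# The one-pass space complexity of approximating every Max-CSP

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to polylogarithmic factors, the space that a one-pass streaming algorithm needs to approximate a maximum constraint satisfaction problem. The result covers every finite predicate family and every ratio outside a countable set of thresholds. The answer is always one of
$$1,\quad n^{1/2},\quad n^{2/3},\quad n^{3/4},\quad\dots,\quad n.$$
The algorithms need no degree bound, and the lower bounds hold for all streaming algorithms, not only for sketches.

As applications we prove two conjectures of Singer. For Max-$k$AND, the sketching ratio is optimal among all algorithms using $o(\sqrt n)$ space. For Max-DICUT, the space exponent tends to $1$ as the ratio tends to $1/2$.

## 1. Introduction

Fix $k,q\ge2$ and a nonempty family $\mathcal F$ of predicates $[q]^k\to\{0,1\}$, none identically zero. An instance $\Psi$ is a stream of $\mathrm{poly}(n)$ constraints in adversarial order, with repetitions allowed. Each constraint applies a predicate from $\mathcal F$ to $k$ distinct variables out of $n$. The value $\mathrm{val}(\Psi)$ is the largest fraction of constraints that one assignment satisfies.

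An $\alpha$-approximation outputs a number in $[\alpha\,\mathrm{val}(\Psi),\mathrm{val}(\Psi)]$ with probability at least $2/3$. All algorithms make one pass. The notation $\tilde O$ hides polylogarithmic factors, whose exponents may depend on the fixed parameters.

### Previous results

**Small space.** Chou, Golovnev, Sudan and Velusamy [CGSV24] proved a dichotomy between polylogarithmic and $\Omega(\sqrt n)$ space for *sketching* algorithms. For general streaming algorithms, such a dichotomy was known only in special cases, for example the threshold $4/9$ for Max-DICUT [CGV20].

For Max-$k$AND, Boyland et al. [BHP+22] showed that the sketching threshold is
$$\alpha_k^*=2^{1-k}\bigl(1-(2\lfloor k/2\rfloor+1)^{-2}\bigr)^{\lfloor k/2\rfloor},$$
and that every smaller ratio is achievable in $O(\log n)$ space. For $k=3$ the threshold is $2/9$, while streaming hardness was known only above about $0.236$.

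**Linear space.** Let $\alpha_{\rm LP}$ be the integrality ratio of the basic linear program. Ratios above $\alpha_{\rm LP}$ need $\Omega(n)$ space [STV26, FMW26], extending [KK19]. Ratio $\alpha_{\rm LP}-\varepsilon$ is achievable in $n^{1-\Omega_\varepsilon(1)}$ space [ABF26], extending [ABFS26]. Random sampling gives every ratio below $1$ in $\tilde O(n)$ space.

**In between.** Max-DICUT has a $0.485$-approximation in $\tilde O(\sqrt n)$ space ([SSSV23]; see [Sin25]). No lower bound better than $\Omega(\sqrt n)$ was known for it at any ratio below $\alpha_{\rm LP}=1/2$. Singer [Sin23] used oblivious rounding to beat $\alpha_k^*$ for Max-$k$AND in $\tilde O(n^{1-1/k})$ space on bounded-degree instances, and asked whether the degree bound can be removed.

### New results

**Theorem 1.** For every $\mathcal F$ there are thresholds $\alpha_1(\mathcal F)\le\alpha_2(\mathcal F)\le\cdots$ such that, for all $t\ge1$ and $\alpha\in(0,1]$:

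* if $\alpha<\alpha_t(\mathcal F)$, there is an $\alpha$-approximation using $\tilde O(n^{1-1/t})$ space;
* if $\alpha>\alpha_t(\mathcal F)$, every $\alpha$-approximation uses $\Omega(n^{1-1/(t+1)})$ space, even on bounded-degree instances.

Thus the complexity is polylogarithmic below $\alpha_1$, and is $\tilde\Theta(n^{1-1/t})$ strictly between $\alpha_{t-1}$ and $\alpha_t$. The linear-space results quoted above imply $\alpha_t\to\alpha_{\rm LP}$ and give $\tilde\Theta(n)$ on $(\alpha_{\rm LP},1)$. The case $t=1$ is a polylogarithmic versus $\sqrt n$ dichotomy for general streaming algorithms.

Section 2 defines the thresholds combinatorially. We use that definition to prove two further theorems.

**Theorem 2.** For every $k\ge2$, $\alpha_1(\text{Max-}k\text{AND})=\alpha_k^*$. So beating $\alpha_k^*$ requires $\Omega(\sqrt n)$ space. Moreover, if an oblivious algorithm has ratio $\alpha$, then ratio $\alpha-\varepsilon$ is achievable on all instances in $\tilde O(n^{1-1/k})$ space.

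For $k=3$, the lower bound is Conjecture 6 of [Sin25]. The last statement answers the question from [Sin23].

**Theorem 3.** For every $t$, $\alpha_t(\text{Max-DICUT})<1/2$. So for every $\delta>0$ there is $\varepsilon>0$ such that ratio $1/2-\varepsilon$ requires $\Omega(n^{1-\delta})$ space.

This proves Conjecture 9 of [Sin25], together with the hierarchy proposed there, for all streaming algorithms. Since $\alpha_t\to1/2$, infinitely many of the exponents $1-1/t$ occur for Max-DICUT alone.

We do not decide what happens exactly at a threshold. We also give no procedure for computing $\alpha_t(\mathcal F)$ in general, and we leave open whether $\alpha_1$ always equals the sketching threshold.

### Ideas and credits

An algorithm can cheaply follow a sampled constraint forward in time. With $n^{1-1/t}$ samples, it can make $t$ such explorations meet. It can therefore count trees that have at most $t$ "sources". We show that these counts are all that matters.

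The exponent $1-1/t$ and the use of hypercontractivity come from the hidden matching and hypermatching problems [GKKRW07, VY11]. Tracking Fourier mass through a stream follows [KK19, CKKP22]. We also use colour coding [AYZ95] and a complex contraction inequality in the spirit of [Wei79]. Section 3 draws on variable splitting [Tre01] and on the multiscale orders of [CMM07].

Throughout, $C$ and $c$ in inequalities denote positive constants independent of $n$ and of the stream.

## 2. The characterization

**Templates.** A *phase* is a pair $j=(h,f)$ consisting of a time $h\in[T]$ and a predicate $f\in\mathcal F$. A *template* $\mathsf M$ consists of

* a finite set $V$ of *types*, with a distribution $\pi$ of full support;
* a probability distribution $\mu_j(\xi_1,\dots,\xi_k)$ on $\{\text{phases}\}\times V^k$.

It describes an instance whose variables have types distributed as $\pi$, and whose constraints are drawn from $\mu$ and arrive in order of time.

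The *degree* $\deg_{j,i}(\xi)$ is the $\mu$-probability of phase $j$ with $\xi$ in position $i$, divided by $\pi(\xi)$. A *$T$-template* has times in $[T]$ and all degrees at most $T$.

A *fractional assignment* $p$ gives each type a distribution on $[q]$. Extending the predicates multilinearly, put
$$\mathrm{val}(\mathsf M)=\max_p\ \mathbb E_\mu\, f(p(\xi_1),\dots,p(\xi_k)).$$

**Sources.** Our hypergraphs have ordered $k$-tuples of distinct vertices as edges, and no isolated vertices. Suppose the edges are listed in some order. Let $\mathrm{old}(\omega)$ be the number of vertices of the edge $\omega$ that lie on earlier edges.

Call $\omega$ a *source* if $\mathrm{old}(\omega)=0$. Otherwise $\omega$ makes $\mathrm{old}(\omega)-1$ *merges*. With $\ell$ edges and $v$ vertices we have $\sum_\omega\mathrm{old}(\omega)=k\ell-v$, so
$$\#\text{merges}=\#\text{sources}-1+\bigl[(k-1)\ell+1-v\bigr].\tag{1}$$
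For a connected hypergraph the bracket is nonnegative. It vanishes exactly when the vertex–edge incidence graph is a tree.

**Trees.** A *tree* $\tau$ is a hypergraph whose incidence graph is a tree, with a phase $j(\omega)$ on each edge, and with the edges listed in order of nondecreasing time. Deleting edges cannot create merges. So by (1), a subtree of $\tau$ has at most as many sources as $\tau$.

The *density* of $\tau$ in $\mathsf M$ is
$$d(\tau,\mathsf M)=\sum_{\xi:V(\tau)\to V}\ \prod_{\omega}\mu_{j(\omega)}(\xi|_\omega)\prod_{y\in V(\tau)}\pi(\xi_y)^{1-\deg_\tau y}.\tag{2}$$
In a $T$-template, a tree with $\ell$ edges has density at most $T^\ell$.

**Definition.** A pair $(\gamma,\beta)$ is *$t$-hard* if for every $\varepsilon>0$ there is $T$ such that, for every $L$, there are $T$-templates $\mathsf Y,\mathsf N$ with
$$\mathrm{val}(\mathsf Y)\ge\gamma-\varepsilon,\qquad \mathrm{val}(\mathsf N)\le\beta+\varepsilon,\qquad |d(\tau,\mathsf Y)-d(\tau,\mathsf N)|\le 1/L$$
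for all trees $\tau$ with at most $L$ edges and at most $t$ sources. Set
$$\alpha_t(\mathcal F)=\inf\{\beta/\gamma:\ 0\le\beta\le\gamma\le1,\ \gamma>0,\ (\gamma,\beta)\text{ is $t$-hard}\}.$$
The set is nonempty, since we may take $\mathsf Y=\mathsf N$.

**Theorem 4.** Let $0\le\beta<\gamma\le1$.

(a) If $(\gamma,\beta)$ is not $t$-hard, then $\mathrm{val}\ge\gamma$ can be distinguished from $\mathrm{val}\le\beta$ in $\tilde O(n^{1-1/t})$ space.

(b) If $(\gamma,\beta)$ is $t$-hard and $0<\varepsilon<(\gamma-\beta)/2$, then distinguishing $\mathrm{val}\ge\gamma-\varepsilon$ from $\mathrm{val}\le\beta+\varepsilon$ requires $\Omega(n^{1-1/(t+1)})$ space, even on bounded-degree instances.

*Proof of Theorem 1 from Theorem 4.* Suppose $\alpha<\alpha'<\alpha_t$. Run amplified versions of (a) for the pairs $(\gamma,\alpha'\gamma)$, with $\gamma$ in a fine grid. Output $\alpha'\gamma$ for the largest accepted $\gamma$. Since $\mathrm{val}\ge q^{-k}$, this is an $\alpha$-approximation.

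If $\alpha>\alpha_t$, apply (b) to a $t$-hard pair and an $\varepsilon$ with $\beta+\varepsilon<\alpha(\gamma-\varepsilon)$. ∎

## 3. The algorithm

We associate with every stream a $T$-template of nearly the same value, where $T$ depends only on the accuracy. The template is never stored. It is designed so that moving forward in its time corresponds to moving forward in the stream.

### 3.1 The template of a stream

Let $R$ be a large integer, and put $D=R^3$ and $\Delta=4k2^D$. Repeat each constraint $R$ times and regard the copies as distinct. Let $m$ be the length of the resulting stream. Each variable $v$ that occurs has degree $d_v\ge R$.

Number the occurrences of $v$ *from the end of the stream*, placing them in *slots* $1,2,\dots,d_v$. Higher slots are empty. Split the slots into consecutive blocks $B_0,B_1,\dots$ of sizes $s_u=2^{\lfloor u/R\rfloor}$. For $u<0$, let $B_u$ consist of one empty slot.

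Let $u_v$ be the index of the block containing slot $d_v$. Then
$$\sum_{0\le u'\le u}s_{u'}\le2Rs_u,\qquad s_{u_v}\le 2d_v/R.\tag{3}$$
In particular, the blocks with $u\le u_v-R^2$ hold at most $4\cdot2^{-R}d_v$ occurrences.

The times of the template are the strings $h\in\{0,\dots,D-1\}^R$, in lexicographic order.

A *frame* is a triple $(v,b,w)$, where $0\le b<u_v+D$ and $w$ is a string of length less than $R$. A *type* is a frame together with pairs $(r^a,h^a)$ for $a=0,\dots,D-1$. Here $r^a$ is a slot in $B_{b-a}$, and $h^a$ is a time with prefix $wa$.

Give the frame total $\pi$-weight $s_bD^{-|w|}/(R\Delta m)$, spread uniformly over its types. Within a frame, the $D$ pairs are then independent and uniform. By (3), the weights sum to at most $\sum_v4\cdot2^Dd_v/(\Delta m)=1$. Put any remaining weight on an isolated type.

To sample from $\mu$, choose a uniform constraint $e$ and a uniform time $h$. The phase consists of $h$ and the predicate of $e$. Then choose the type in each position $i$ independently, as follows.

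1. Let $v$ be the $i$-th variable of $e$, and let $r\in B_u$ be the slot of $e$ at $v$.
2. Choose $\kappa\in[R]$ uniformly, and put $a=h_\kappa$.
3. Take a uniform type of the frame $(v,u+a,h_{<\kappa})$, conditioned on $(r^a,h^a)=(r,h)$.

Call the law of this type $\lambda_{e,h,i}$.

Say that a type $\xi$ with frame $(v,b,w)$ *holds* $(e,h,i)$ if $v$ is the $i$-th variable of $e$ and, for some $a$, we have $h^a=h$ and slot $r^a$ contains $e$. Given $\xi$ and $h$, at most one $e$ qualifies. Direct substitution gives
$$\varrho_{e,h,i}(\xi):=\frac{\lambda_{e,h,i}(\xi)}{mD^R\,\pi(\xi)}=\begin{cases}\dfrac{\Delta s_{b-a}}{Ds_b}&\text{if $\xi$ holds }(e,h,i),\\[2mm]0&\text{otherwise.}\end{cases}$$
So all degrees are at most $\Delta$. We have defined a $T$-template $\mathsf M_\Psi$ with $T=\max(\Delta,D^R)$.

**Lemma 5.** $\mathrm{val}(\Psi)\le\mathrm{val}(\mathsf M_\Psi)\le\mathrm{val}(\Psi)+O_{k,q}(R^{-1/2})$.

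*Proof.* For the first inequality, give each type the value of its variable.

For the second, fix a fractional assignment $p$ and a variable $v$. Let $\bar p(b,w)$ be the mean of $p$ on the frame $(v,b,w)$. Define
$$p_v(h)=\frac1{RD}\sum_{\kappa,a}\bar p(u_v+a,h_{<\kappa}).$$
For a constraint $e$ with $v$ in position $i$, let $p_{v,e}(h)$ be the mean of $p$ under $\lambda_{e,h,i}$. We claim that, for uniform $e\ni v$ and uniform $h$,
$$\mathbb E\|p_{v,e}(h)-p_v(h)\|_2=O(R^{-1/2}).\tag{4}$$
We may discard the constraints whose block index satisfies $u\le u_v-R^2$. For the others, we make three replacements.

First, let $\sigma^2_{b,w,a}$ be the variance of $\mathbb E[p\mid r^a,h^a]$ within a frame, summed over the $q$ coordinates. The pairs are independent, so $\sum_a\sigma^2_{b,w,a}\le1$. Hence, for each $w$,
$$\sum_{u\text{ kept}}\sum_a\frac{s_u}{d_v}\cdot\frac1D\,\sigma^2_{u+a,w,a}\le\frac{2(D+R^2)}{RD}\le\frac4R.$$
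So replacing $p_{v,e}(h)$ by $\frac1R\sum_\kappa\bar p(u+h_\kappa,h_{<\kappa})$ costs at most $2R^{-1/2}$ in $L^2$.

Second, for fixed $u$, the vectors
$$\bar p(u+h_\kappa,h_{<\kappa})-\frac1D\sum_a\bar p(u+a,h_{<\kappa}),\qquad\kappa=1,\dots,R,$$
are martingale differences with second moment at most $1$. Their average has $L^2$ norm at most $R^{-1/2}$.

Third, replacing $u$ by $u_v$ changes the average over $a$ by at most $2R^2/D$. This proves (4).

The multilinear extensions of the predicates are Lipschitz. By (4), the value of $p$ is within $O_{k,q}(R^{-1/2})$ of the average, over $h$, of the value on $\Psi$ of the fractional assignment $(p_v(h))_v$. Each of these values is at most $\mathrm{val}(\Psi)$. ∎

### 3.2 Estimating densities

**Lemma 6.** Fix $R$, a tree $\tau$ with at most $t$ sources, and $\eta>0$. Given an upper bound $\bar m$ on $m$, one can estimate $d(\tau,\mathsf M_\Psi)$ within $\eta$, with probability $1-\eta$, in $\tilde O(\bar m^{1-1/t})$ space. The space bound holds even if $m>\bar m$.

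*Proof.* Let $\tau$ have $\ell$ edges. At each vertex declare one incidence *primary*. The other $\ell-1$ incidences are *secondary*. Expanding $\mu$ in (2) gives
$$d(\tau,\mathsf M_\Psi)=\frac1{mD^R}\sum_{(e_\omega),(\xi_y)}\ \prod_{\text{primary}}\lambda_{e_\omega,h_\omega,i}(\xi_y)\prod_{\text{secondary}}\varrho_{e_\omega,h_\omega,i}(\xi_y).\tag{5}$$
Here $e_\omega$ ranges over constraints with the predicate of $\omega$, $h_\omega$ is the time of $\omega$, and $y$ is the $i$-th vertex of $\omega$.

The summands do not depend on the choice of primary incidences. Choose them to point towards a given edge $\omega_0$. A type determines the constraints at its secondary incidences, so summing from the leaves shows:

$(*)$ For any $\omega_0$ and $e$, the terms of (5) with $e_{\omega_0}=e$ total at most $C/m$.

**Cutting the tree.** Now make the earliest incidence at each vertex primary. At each non-source edge, keep one secondary incidence and cut the others. If there are $r\le t$ sources, this makes $r-1$ cuts, by (1). It leaves $r$ pieces, each rooted at a source.

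An *exploration* of a piece produces a weight $W\in[0,C]$ as follows.

1. Give the source a uniform constraint. Start with weight $1$ if its predicate is correct, and $0$ otherwise.
2. When an edge has received a constraint, draw a type from $\lambda$ at each of its primary incidences.
3. At each secondary incidence of such a vertex, read off the constraint that the type holds, and multiply the weight by $\varrho$. If there is no such constraint with the correct predicate, the weight becomes $0$.
4. If that incidence is uncut, pass the constraint to its edge. If it is cut, record the constraint as a *claim* about that edge.

For independent explorations $X_1,\dots,X_r$ of the pieces, put
$$\Phi=D^{-R}m^{r-1}\,W_1\cdots W_r\,\mathbf 1[\text{all $r-1$ claims are correct}].$$
By (5), $\mathbb E\Phi=d(\tau,\mathsf M_\Psi)\le C$.

**Variance.** Apply $(*)$ to the subtree formed by a piece and the edges about which it makes claims. This shows that
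$$\mathbb E\bigl[W\cdot\mathbf 1[\text{a given edge or claim receives }e]\bigr]\le C/m.$$
The cuts join the pieces into a tree. For nonempty $A\subseteq[r]$, root this tree at a member of $A$ and integrate out the pieces outside $A$, starting from the leaves. Each must agree with its parent, so each contributes a factor $C/m$. Hence $\mathbb E[\Phi\mid X_A]\le Cm^{|A|-1}$.

Run $Q$ independent explorations of each piece, and average $\Phi$ over all $Q^r$ combinations. The variance of this average is at most
$$\sum_{A\ne\emptyset}Q^{-|A|}\,\mathbb E\bigl[\mathbb E[\Phi\mid X_A]^2\bigr]\le C\sum_{a=1}^r\frac{m^{a-1}}{Q^a}.$$
This is as small as we like when $Q$ is a large constant times $\bar m^{1-1/t}$.

**One exploration in polylogarithmic space.** Choose the source constraint by reservoir sampling. Whenever a reservoir changes its sample, restart the work that depends on that sample.

Suppose we must draw a type at the variable $v$ of a constraint $e$, for an edge of time $h$. Draw $\kappa$ and the times $h^{a'}$ immediately, and put $a=h_\kappa$. Count the later occurrences of $v$. At the end of the stream, this count gives the block index $u$ of $e$.

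The secondary edges at this vertex have times at least $h$. So they can use only pairs with $a'\ge a$. For $a'=a$, the constraint is $e$ itself. For $a'>a$, we need a uniform slot of $B_{u+a-a'}$. If this index is negative, the slot is empty. Otherwise the block consists of later occurrences of $v$, and by (3) it contains at least a $1/(2R2^D)$ fraction of them.

For each $a'>a$, keep $O(\log n)$ independent reservoir samples of the later occurrences of $v$. Give each sample its own slot counter and its own recursive continuation of the exploration. At the end, use the first sample that lies in the required block. It is uniform in that block, and it exists with probability at least $1-n^{-3}$.

The recursion has constant depth. The weights are computed from the counters at the end. ∎

*Proof of Theorem 4(a).* Since $(\gamma,\beta)$ is not $t$-hard, there is $\varepsilon$ such that every $T$ has an $L$ for which no suitable pair of templates exists. Choose $R$ so that the error in Lemma 5 is at most $\varepsilon/2$. This fixes $T$, and then $L$.

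We may assume the stream has length $O(n)$. Indeed, independently sampling about $Cn$ constraints of a longer stream changes its value by at most $\varepsilon/2$ with high probability, by a Chernoff bound and a union bound over assignments. We run all $O(\log n)$ sampling rates $2^{-i}$ in parallel and select the right one at the end.

By Lemma 6, estimate within $1/(3L)$ the densities of all trees with at most $L$ edges and at most $t$ sources. Accept if the estimates are within $1/(2L)$ of the densities of some $T$-template of value at least $\gamma-\varepsilon$. After rounding the estimates to a fine grid, this test is a lookup in a fixed finite table.

Instances of value at least $\gamma$ are accepted. Accepting an instance of value at most $\beta$ would contradict the choice of $L$. ∎

## 4. A communication lower bound

Put $\theta=t/(t+1)$. Fix a number $J$ of *rounds*, a finite probability space $\mathcal X$, and maps $\varphi_1,\dots,\varphi_J$ defined on $\mathcal X^k$.

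For $n$ divisible by $k$, let $M_1,\dots,M_J$ be independent uniform partitions of the *nodes* $[n]$ into ordered $k$-tuples. Each edge $e\in M_j$ carries a symbol $z_e$, generated in one of two ways.

* **Planted model.** The nodes get independent labels $x_v\sim\mathcal X$. Independently for each edge, $z_e=\bot$ (an erasure) with probability $1/2$, and $z_e=\varphi_j(x|_e)$ otherwise. Let $\nu_j$ be the law of one such symbol, and let $Z_j$ be its support.
* **Null model.** All symbols are independent, with laws $\nu_j$.

Player $j$ sees $M_{\le j}$, the earlier messages $\Pi_{<j}$, and the symbols $z_j$ on $M_j$. The player then sends an $s$-bit message $\Pi_j$.

In this section and the next, edges of hypergraphs are labelled by rounds and listed in nondecreasing order of round. A hypergraph is *proper* if its edges of the same round are disjoint. In a proper hypergraph, each edge meets at most $kJ$ others and is within $J$ steps of a source. Hence
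$$\#\text{edges}\le C\cdot\#\text{sources}.\tag{6}$$

**Theorem 7.** Suppose that on every proper tree with at most $t$ sources, independent vertex labels make the values $\varphi_{j(\omega)}(x|_\omega)$ mutually independent. Then for every $\eta>0$ there is $c_0>0$ such that the following holds for large $n$. If $s\le c_0n^\theta$, the planted and null laws of $(M,\Pi)$ are within $\eta$ in total variation.

### 4.1 The likelihood ratio

We may assume that the protocol is deterministic and that $s=\lfloor c_0n^\theta\rfloor$. Unless stated otherwise, expectations over $(M,\Pi)$ are in the null model.

Let $A_j$ be the set of symbol vectors $z_j$ that produce $\Pi_j$, given $M_{\le j}$ and $\Pi_{<j}$. Write $\nu(A_j)$ for its product measure. Let $G_j$ be the event that $\nu(A_i)\ge2^{-2s}$ for all $i\le j$, and put $G=G_J$. Then $\Pr[\neg G]\le J2^{-s}$.

Choose real orthonormal bases $\psi_{j,0}=1,\psi_{j,1},\dots$ of $L^2(\nu_j)$. An *indexed set* $S$ is a set of edges of the matchings, with a nonzero basis index on each edge. Let $\psi_S$ be the corresponding product of basis functions, and let $S_j$ be the part of $S$ in round $j$. Define
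$$\mathsf c(S)=\mathbb E_{\rm planted}\,\psi_S,\qquad \mathsf a(S)=\prod_j\mathbb E[\psi_{S_j}\mid z_j\in A_j].$$
The coefficient $\mathsf c$ is multiplicative over connected components, and $|\mathsf c(S)|\le C^{|S|}$. By hypothesis, it vanishes if some component is a tree with at most $t$ sources.

Put $g_j=\mathbf 1_{A_j}/\nu(A_j)$. The likelihood ratio of $(M,\Pi)$ is $\mathbb E_x\prod_j\mathbb E[g_j\mid x]$. Expanding each $g_j$ shows that it equals $\Lambda(1)$, where
$$\Lambda(\lambda)=1+\sum_{\ell\ge1}\lambda^\ell\Lambda_\ell,\qquad\Lambda_\ell=\sum_{|S|=\ell}\mathsf c(S)\,\mathsf a(S).$$
We bound the coefficients up to a degree $K$, where $s\le K\le n^\theta$. We then control the remaining terms by analytic continuation.

### 4.2 Low degrees

The following level inequality carries an arbitrary weight function $g$. This is what lets us work in $L^2$ through all the rounds.

**Lemma 8.** Suppose $\nu(A)\ge2^{-2K}$ and $0\le a\le K$. For every real function $g$ of $z_j$,
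$$\sum_{U\subseteq M_j,\ |U|=a}\mathbb E[g\psi_U\mid A]^2\le(CK/a)^a\,\mathbb E[g^2\mid A].$$
The sum is over indexed sets, and the factor is $1$ when $a=0$.

*Proof.* The case $a=0$ is Jensen's inequality. Otherwise let $\nu_{\min}$ be the smallest atom of $\nu_j$. General hypercontractivity [O'D14, Chapter 10] states that, for $1<p<2$, the noise operator with parameter $\sqrt{\nu_{\min}(p-1)}$ is a contraction from $L^p$ to $L^2$.

Together with Hölder's inequality, this bounds the left side by
$$\frac{\|g\mathbf 1_A\|_p^2}{(\nu_{\min}(p-1))^{a}\,\nu(A)^2}\le\frac{\nu(A)^{2/p-2}}{(\nu_{\min}(p-1))^{a}}\,\mathbb E[g^2\mid A].$$
Take $p=1+a/(2K)$, so that $\nu(A)^{2/p-2}\le4^a$. ∎

**Lemma 9.** For $1\le\ell\le K$ and large $n$,
$$\|\mathbf 1_G\Lambda_\ell\|_2\le\bigl(C(K/n^\theta)^{c}\bigr)^\ell,$$
where $C$ and $c$ do not depend on $K$ or $s$.

*Proof.* The *profile* of $S$ records, for each round $j$, its number $\ell_j$ of edges, $a_j$ of sources, and $b_j$ of merges. There are at most $C^\ell$ profiles with $\ell$ edges, so it suffices to treat one.

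Put $a=\sum a_j$ and $b=\sum b_j$. If $\mathsf c(S)\neq0$, each component is either a non-tree or a tree with at least $t+1$ sources. By (1) and (6), we may therefore assume
$$b\ge\theta a,\qquad a\ge\ell/C.\tag{7}$$

**Colouring.** Give each node $v$ a colour $\chi(v)\in\prod_j\{0,\dots,|Z_j|-1\}$. Call an indexed set $S$ in rounds $\le j$ *$j$-valid* if both of the following hold.

* It has the prescribed profile in those rounds.
* For every node $v$ it covers and every $i\le j$, the entry $\chi(v)_i$ is the index in $S$ of the round-$i$ edge at $v$. An absent edge has index $0$.

By (1), the profile fixes the number of covered nodes. So for uniform $\chi$, all sets with this profile are $J$-valid with the same probability, which is at least $C^{-\ell}$. By the triangle inequality, at a cost of $C^\ell$ it suffices to fix $\chi$ and bound the sum over $J$-valid sets.

A component of a $j$-valid set is *closed* if all its nodes have $\chi(v)_i=0$ for all $i>j$. The other components form its *open part*. Define
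$$X_j(O)=\sum_{\substack{S\ j\text{-valid}\\ \text{with open part }O}}\mathsf c(S\setminus O)\,\mathsf a(S),\qquad \mathcal E_j=\mathbb E\Bigl[\mathbf 1_{G_j}\sum_OX_j(O)^2\Bigr].$$
Then $\mathcal E_0=1$, and the sum we must bound is $X_J(\emptyset)$. We claim that
$$\mathcal E_j\le C^\ell\,(K/a_j)^{a_j}\,(\ell/n)^{b_j}\,\mathcal E_{j-1}.\tag{8}$$

**The extensions in round $j$.** Fix $M_{\le j}$ and $\Pi_{<j}$. Call a node *fresh* if $\chi(v)_i=0$ for all $i<j$.

Take a $(j-1)$-valid set with open part $O$. Any $j$-valid extension must contain the set $F(O)$ of edges of $M_j$ that meet a node of $O$ with $\chi(v)_j\ne0$. Say that $O$ *survives* if:

* each node on $F(O)$ is fresh or belongs to $O$;
* $\chi(\cdot)_j$ is constant on each edge of $F(O)$, which fixes the index of that edge;
* $F(O)$ has $\ell_j-a_j$ edges and makes $b_j$ merges.

If $O$ does not survive, there is no valid extension. If it does, the valid extensions add $F(O)$ and any set $U$ of $a_j$ edges, each consisting of fresh nodes with a common nonzero value of $\chi(\cdot)_j$.

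Such edges are automatically disjoint from the old set and from $F(O)$. Thus the choices for $U$ do not depend on $O$. We may require the edges of $U$ to be open, since a closed single edge has $\mathsf c=0$.

Let $O'$ be the open part of $O\cup F(O)$. The new open part is $O'\cup U$. It determines $U$, which is its set of round-$j$ sources. Therefore
$$X_j(O'\cup U)=\mathbb E[g_{O'}\psi_U\mid A_j],$$
where
$$g_{O'}=\sum_{\substack{O\text{ surviving}\\ \text{and giving }O'}}X_{j-1}(O)\ \mathsf c\bigl((O\cup F(O))\setminus O'\bigr)\ \psi_{F(O)}.$$

The functions $\psi_{F(O)}$ in this sum are distinct, and hence orthonormal. Indeed, each newly closed component contains an edge of $F(O)$. The colours and the matchings determine a valid component from any one of its edges. So $O'$ and $F(O)$ determine $O$.

Apply Lemma 8 to each $g_{O'}$, and average over $\Pi_j$. The conditional expectation of $\mathbf 1_{G_j}\sum X_j^2$ is then at most
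$$\mathbf 1_{G_{j-1}}\,C^\ell(K/a_j)^{a_j}\sum_OX_{j-1}(O)^2\,\mathbf 1[O\text{ survives}].$$

Now average over $M_j$, which is independent of $X_{j-1}$ and $G_{j-1}$. Reveal the positions in $M_j$ of the at most $k\ell$ nodes of $O$, one at a time. Each lands in the edge of a previously revealed node with conditional probability at most $2k^2\ell/n$. Survival requires at least $b_j$ such events. So it has probability at most $2^{k\ell}(2k^2\ell/n)^{b_j}$. This proves (8).

**Conclusion.** Since $(\ell/a_j)^{a_j}\le e^\ell$, inequalities (7) and (8) give
$$\mathcal E_J\le C^\ell(K/\ell)^a(\ell/n)^{\theta a}\le C^\ell(K/n^\theta)^a\le C^\ell(K/n^\theta)^{\ell/C}.\qquad∎$$

### 4.3 High degrees

For a complex function $g$ of one round-$j$ symbol, define a function on $\mathcal X^k$ by
$$R_\lambda g=\mathbb Eg+\lambda\bigl(\mathbb E[g\mid x]-\mathbb Eg\bigr).$$

**Lemma 10.** Let $p\ge2$ be even. For all $\lambda$ in some complex neighbourhood of $[0,1]$, and for all $g$, we have $\|R_\lambda g\|_p\le\|g\|_p$.

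*Proof.* Write $\mathbb E[g\mid x]=a+h(x)$, where $a=\mathbb Eg$. Let $u=\max|h|$, and normalize so that $|a|+u=1$. Put $N(\lambda)=\mathbb E|a+\lambda h|^p$.

Let $\delta(x)=(g(\varphi_j(x))-g(\bot))/2$. Then $h=\delta-\mathbb E\delta$, so $|\delta|\ge u/2$ at some point. At that point $|a+h|^2+|\delta|^2\ge1/64$, as one sees by treating $u\le1/4$ and $u>1/4$ separately. The parallelogram law and Jensen's inequality now give
$$\|g\|_p^p\ge\mathbb E\bigl(|a+h|^2+|\delta|^2\bigr)^{p/2}\ge N(1)+cu^2.$$

On the real line, $N$ is convex and is minimized at $0$. Hence $N\le N(1)$ on $[0,1]$.

Also, $N$ is a polynomial in $\lambda$ and $\bar\lambda$. Its linear terms vanish, and its higher coefficients are $O(u^2)$. So $N$ is $Cu^2$-Lipschitz on $|\lambda|\le2$. It follows that $N(\lambda)\le\|g\|_p^p$ within a fixed distance of $[0,1]$. ∎

*Proof of Theorem 7.* Take an even $p\ge J$. Choose an open convex neighbourhood $\Omega$ of $[0,1]$, inside $\{|\lambda|<2\}$, on which Lemma 10 holds for every round.

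Contractions on $L^p$ tensorize, and the edges of one matching have independent labels. Hence, on the event $G$ and for $\lambda\in\Omega$, Hölder's inequality gives
$$|\Lambda(\lambda)|=\Bigl|\mathbb E_x\prod_jR_\lambda^{\otimes M_j}g_j\Bigr|\le\prod_j\|g_j\|_p\le2^{2sJ}.$$

Put $B=\sum_{\ell=1}^K2^\ell|\Lambda_\ell|$. The tail $H(\lambda)=\sum_{\ell>K}\lambda^\ell\Lambda_\ell$ is bounded on $\Omega$ by $2^{2sJ}+1+B$, and vanishes to order at least $K$ at $0$.

Map $\Omega$ conformally onto the unit disc, fixing $0$. Let $\vartheta<1$ be the modulus of the image of $1$. The Schwarz lemma gives
$$|H(1)|\le\vartheta^K(2^{2sJ}+1+B).$$
Taking $K$ to be a large constant multiple of $s$, we obtain $|\Lambda(1)-1|\le2B+2^{-s}$ on $G$.

The total variation distance is therefore
$$\mathbb E(1-\Lambda(1))_+\le(J+1)2^{-s}+2\,\mathbb E[\mathbf 1_GB].$$
By Lemma 9, this is at most $\eta$ when $c_0$ is small and $n$ is large. ∎

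## 5. From equal tree statistics to hard instances

Theorem 7 compares a planted model with pure noise, but we must compare two structured instances. We connect them by a finite chain of steps. In each step, both sides are indistinguishable from the same noise.

### 5.1 Systems and their lifts

Fix a predicate $f_j$ for each round $j$. A *system* $P$ consists of a finite set $V$, permutations $\sigma_{j,i}$ of $V$ with $\sigma_{j,1}=\mathrm{id}$, and functions $b_j:V\to\{0,1\}$.

The round-$j$ edges of $P$ are the tuples $(\sigma_{j,1}a,\dots,\sigma_{j,k}a)$ for $a\in V$. Such an edge is *active* if $b_j(a)=1$. Active edges are regarded as constraints $f_j$, and $\mathrm{val}(P)$ is their best fractional value. We write $+$ for disjoint union.

A homomorphism from a tree $\tau$ to the edges of $P$, preserving rounds and positions, is determined by the image of one vertex. That image is arbitrary. Let $\mathcal L(\tau,P)$ be the law of the activity bits on the edges of $\tau$ under a uniform homomorphism.

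The *lift* of $P$ is the following random instance on $[n]\times V$.

1. Draw the matchings $M_j$, and erase each edge with probability $1/2$.
2. For each surviving $(v_1,\dots,v_k)\in M_j$ and each active round-$j$ edge $(a_1,\dots,a_k)$, put $f_j$ on $((v_1,a_1),\dots,(v_k,a_k))$.
3. Rename the variables within each fibre $\{v\}\times V$ by an independent uniform bijection onto $\{v\}\times[|V|]$.
4. Present the rounds in order, each sorted by the new names.

Every variable has degree at most $J$.

Consider public-coin one-way protocols in which player $j$ sees $M_j$, its erasures, and the round-$j$ constraints. Write $P\approx P'$ if $|V|=|V'|$ and, for every $\eta>0$, there is $c>0$ such that messages of $cn^\theta$ bits distinguish the two lifts with advantage at most $\eta$ for large $n$.

This is an equivalence relation. Also, $P\approx P'$ implies $P+A\approx P'+A$, because the players can generate the lift of $A$ themselves and rename with public coins.

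We prove equivalences using the following criterion.

**Criterion.** Suppose two planted models satisfy the hypothesis of Theorem 7 and have the same laws $\nu_j$. Suppose one rule turns $(M_j,z_j)$ into constraints, and produces the lift of $P$ in the first model and of $P'$ in the second, up to renamings within fibres. Then $P\approx P'$.

To see this, rename uniformly with public coins, and compare both models with their common null model.

**Proposition 11.** Suppose $|V|=|V'|$, and $\mathcal L(\tau,P)=\mathcal L(\tau,P')$ for all proper trees with at most $t$ sources. Then there are an integer $r\ge1$ and a possibly empty system $A$ such that
$$NrP+A\approx NrP'+A\qquad\text{for every }N\ge1.$$

*Proof.* By (6), the trees in question have at most $L$ edges, for some $L$.

The free group on generators $s_{j,i}$, for $i\ge2$, acts on $V$ and $V'$ through the given permutations. Put $s_{j,1}=1$. Free groups are residually finite. So both actions factor through a finite quotient $\Gamma$ in which no nonempty reduced word of length at most $2L$ is trivial.

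For $\zeta\in\mathcal Z:=\mathbb F_2^{[J]\times\Gamma}$, let $\mathrm{Cay}(\zeta)$ be the system on $\Gamma$ with $\sigma_{j,i}g=s_{j,i}g$ and $b_j(g)=\zeta(j,g)$. A path in a proper tree spells a nonempty reduced word. So every homomorphism from one of our trees into this Cayley system is injective.

**Step 1: passing to Cayley systems.** For $a\in V$, put $\zeta_a(j,g)=b_j(ga)$. We claim that
$$|\Gamma|\,P\approx Q:=\sum_{a\in V}\mathrm{Cay}(\zeta_a).$$

Both systems can be realized on $V\times\Gamma$, with activity bits $b_j(a)$. In the first, the generators act on $V$ only. In the second they act diagonally; the map $(a,g)\mapsto(g^{-1}a,g)$ identifies this system with $Q$.

Take uniform labels $x_v\in\Gamma$. The symbol on a surviving edge $(v_1,\dots,v_k)$ is $(z_2,\dots,z_k)$, where
$$z_i=x_{v_i}^{-1}x_{v_1}\ \text{ in the first model},\qquad z_i=x_{v_i}^{-1}s_{j,i}x_{v_1}\ \text{ in the second}.$$
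Given the label at any one position, the symbol is uniform. Hence the symbols on any tree are independent and uniform.

Put $z_1=1$. For every $y\in\Gamma$ and every $a$ with $b_j(a)=1$, output the constraint on $((v_i,\sigma_{j,i}a,z_iy))_{i\le k}$. The renaming $y\mapsto x_vy$ turns the outputs of the two models into the two lifts. The criterion proves the claim.

Define $\zeta'_a$ and $Q'$ from $P'$ in the same way.

**Step 2: flipping an invisible parity.** Call $S\subseteq[J]\times\Gamma$ *visible* if it lies in the image of a homomorphism from a proper tree with at most $t$ sources. For invisible $S$ and $b\in\mathbb F_2$, put
$$\mathcal Z_b=\Bigl\{\zeta:\sum_{e\in S}\zeta(e)=b\Bigr\},\qquad C_S^b=\sum_{\zeta\in\mathcal Z_b}\mathrm{Cay}(\zeta).$$
We claim that $C_S^0\approx C_S^1$.

In model $b$, the label of a node $v$ is a family $(x_v^g)_{g\in\Gamma}$ of independent uniform elements of $\mathcal Z_b$. For each $g$, the symbol on a surviving edge $(v_1,\dots,v_k)\in M_j$ lists
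$$d_{g,i}=x_{v_1}^g+x_{v_i}^{s_{j,i}g}\in\mathcal Z_0\quad(2\le i\le k),\qquad\text{and the bit }\ x_{v_1}^g(j,g).$$

Put $d_{g,1}=0$. For each $g\in\Gamma$ and $y\in\mathcal Z_0$ with $x_{v_1}^g(j,g)+y(j,g)=1$, output the constraint on $((v_i,s_{j,i}g,y+d_{g,i}))_{i\le k}$. The renaming $(g,y)\mapsto(g,x_v^g+y)$ turns the output into the lift of $C_S^b$.

It remains to check independence on a proper tree with at most $t$ sources. Its $|\Gamma|$ homomorphisms use disjoint sets of labels $x_v^g$ and account for disjoint parts of the symbols. So consider one homomorphism.

Its differences $d_{g,i}$ are independent and uniform. They are also independent of the label $\zeta\in\mathcal Z_b$ at a chosen root. Given the differences, the revealed bits are distinct coordinates of $\zeta$ plus known constants. These coordinates do not include all of $S$, so they are independent and uniform. The criterion applies.

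**Step 3: Fourier inversion.** Let $u(\zeta)$ be the multiplicity of $\zeta$ among the $\zeta_a$, minus its multiplicity among the $\zeta'_a$. Put
$$\hat u(S)=\sum_\zeta u(\zeta)(-1)^{\sum_{e\in S}\zeta(e)}\in\mathbb Z.$$

If $\phi$ is a homomorphism from $\tau$ to the Cayley system, then the maps $y\mapsto\phi(y)a$, for $a\in V$, are exactly the homomorphisms from $\tau$ to $P$. So for uniform $a$, the restriction of $\zeta_a$ to the image of $\phi$ has law $\mathcal L(\tau,P)$. By hypothesis, $\hat u(S)=0$ for every visible $S$.

Fourier inversion now gives an identity of formal sums of Cayley systems:
$$|\mathcal Z|\,(Q-Q')=\sum_{S\text{ invisible}}\hat u(S)\,(C_S^0-C_S^1).$$
Collect the positive terms on the right into $A$ and the negative terms into $A'$. Then $A\approx A'$ by Step 2, and so
$$|\mathcal Z|Q+A\approx|\mathcal Z|Q+A'\cong|\mathcal Z|Q'+A.$$

By Step 1, $rP+A\approx rP'+A$ for $r=|\mathcal Z||\Gamma|$. Applying this $N$ times, and reusing the same $A$, proves the proposition. ∎

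### 5.2 Discretizing templates

We use the standard bounded-differences inequality in the following form. Consider a function of independent uniform permutations and bits, of total length $N$. If a transposition or a bit flip changes it by $O(1)$, then it deviates from its mean by $u$ with probability at most $2\exp(-cu^2/N)$.

**Lemma 12.** Let $(\gamma,\beta)$ be $t$-hard, and let $\eta>0$. There are $\rho>0$, a number $J_1$ of rounds, and predicates for those rounds, with the following property. For all $L$ and $\delta>0$ there are systems $P_Y,P_N$ such that:

* each has at least a $\rho$ fraction of its edges active;
* $\mathrm{val}(P_Y)\ge\gamma-\eta$ and $\mathrm{val}(P_N)\le\beta+\eta$;
* $\mathcal L(\tau,P_Y)$ and $\mathcal L(\tau,P_N)$ are within $\delta$ for all trees, proper or not, with at most $L$ edges and at most $t$ sources.

*Proof.* Take $T$ from the definition of hardness, with $\varepsilon=\eta/2$. We convert any $T$-template $\mathsf M$ into a system.

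**Adding inactive edges.** Put $\bar\mu_j(\xi,1)=\mu_j(\xi)/(2T)$, and let $m_j\le1/2$ be its total mass. Put
$$\bar\mu_j(\xi,0)=(1-m_j)^{1-k}\prod_{i=1}^k\pi(\xi_i)\Bigl(1-\frac{\deg_{j,i}(\xi_i)}{2T}\Bigr).$$
For each phase $j$, $\bar\mu_j$ is a probability distribution on $V^k\times\{0,1\}$. Each of its $k$ type marginals is $\pi$.

Using $\bar\mu_{j(\omega)}(\cdot,b_\omega)$ in (2) therefore defines a law $\mathcal L(\tau,\mathsf M)$ on the bits $(b_\omega)$. It is the law of the bits in a Markov chain indexed by $\tau$.

Expand the products at the inactive edges. Each term replaces an inactive edge by pendant copies of it at some of its vertices. Hence $\mathcal L(\tau,\mathsf M)$ is a fixed polynomial in the densities of subtrees of $\tau$ and the numbers $(1-m_j)^{-1}$. Since $2Tm_j$ is the density of a single edge, it is a Lipschitz function of the subtree densities, uniformly over $T$-templates.

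**Sampling.** Take $N$ vertices, with $\pi(\xi)N+O(1)$ of each type $\xi$. For each phase $j$, fix a list of $N$ entries in which $(\xi,b)$ appears $\bar\mu_j(\xi,b)N+O(1)$ times. Round so that, in every position, the type counts equal those of the vertices.

Order the phases by time, and create $D_1$ rounds for each phase. For each round and each position, independently choose a uniform type-preserving bijection from the list entries to the vertices. This defines a random system with $J_1=T|\mathcal F|D_1$ rounds and $(1+o(1))D_1N/(2T)$ active edges.

Assignments that depend only on the type show that its value is at least $\mathrm{val}(\mathsf M)-o(1)$.

A fixed integral assignment has expected value at most $\mathrm{val}(\mathsf M)+o(1)$. It exceeds its expectation by $\eta/4$ with probability at most $2\exp(-c\eta^2D_1N)$, where $c$ depends only on $T$ and $\mathcal F$. Choose $D_1$, independently of $\mathsf M$ and $L$, so that a union bound over the $q^N$ assignments succeeds.

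Only $O(1)$ edges repeat a vertex, in expectation. So the fractional and integral optima differ by $o(1)$. Hence the expected value of the system is at most $\mathrm{val}(\mathsf M)+\eta/4+o(1)$.

**Tree statistics.** Given $\tau$, repeatedly identify two edges of the same round that have the same vertex in the same position, keeping the earlier one in the list. Each identification removes one edge and $k-1$ vertices, so the result $\tau^*$ is a tree. No new source is created, and homomorphisms from $\tau$ to any system factor uniquely through $\tau^*$.

Explore $\tau^*$ from a uniform vertex of the random system. With probability $1-o(1)$, no vertex is met twice. Up to $o(1)$ error, each new edge has law $\bar\mu_j$ conditioned on the type at which it is entered. So the expected law of the bits tends to $\mathcal L(\tau^*,\mathsf M)$.

Take the disjoint union of all the equally likely outcomes. Its value and its laws are the expected ones. Finally, apply the construction to templates $\mathsf Y,\mathsf N$ whose densities are sufficiently close, with $N$ large. ∎

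### 5.3 Proof of Theorem 4(b)

Let $\eta$ be a small multiple of $\varepsilon$, and take $J_1$ and $\rho$ from Lemma 12.

**Lifts preserve values.** Repeat every round of a $J_1$-round system $D_2$ times, giving $J=J_1D_2$ rounds.

Choose $D_2$ large in terms of $\eta,k,q$. Apply bounded differences and a union bound over the $2^{kn}$ tuples of sets $A_1,\dots,A_k\subseteq[n]$. With probability $1-o(1)$, for every original round and every such tuple, the $D_2$ matchings of that round have
$$\frac{D_2n}{2k}\Bigl(\prod_i\frac{|A_i|}n\pm\eta q^{-k}\Bigr)$$
surviving edges in $A_1\times\dots\times A_k$.

Given an assignment to the lift, let $p(a)$ be the distribution of its values on the copies of $a$. On the event above, the assignment has the value of $p$, up to $O(\eta)$. Every fractional assignment arises in this way, up to $o(1)$. So the lift of a repeated system has the value of that system up to $O(\eta)$, whatever the size of the system.

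**Making the statistics equal.** By (6), there are finitely many proper $J$-round trees with at most $t$ sources. Let $\mathrm{st}(P)$ be the integer vector $(|V|\,\mathcal L(\tau,P))_\tau$ indexed by these trees. It is additive, and it determines $|V|$.

Fix $J$-round systems $R_i$ whose vectors form a basis for the span of all such vectors. Take $P_Y,P_N$ from Lemma 12, with $L$ large enough to cover these trees, and repeat their rounds. Then
$$\frac{\mathrm{st}(P_Y)}{|V_Y|}-\frac{\mathrm{st}(P_N)}{|V_N|}=\sum_ic_i\,\mathrm{st}(R_i),$$
with rational coefficients $c_i=O(\delta)$.

Move the negative terms to the left, and clear denominators. This gives systems $P,P'$ with $\mathrm{st}(P)=\mathrm{st}(P')$. They consist of copies of $P_Y$ and of $P_N$ respectively, except for an $O(\delta)$ fraction of their vertices.

**Conclusion.** Proposition 11 gives $NrP+A\approx NrP'+A$. Choose $\delta$ small, and then $N$ large, so that the exceptional vertices, including those of $A$, form at most an $\eta\rho$ fraction.

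These vertices contribute an $O(\eta)$ fraction of the constraints of each lift. So with probability $1-o(1)$, the two lifts have values at least $\gamma-\varepsilon$ and at most $\beta+\varepsilon$ respectively.

The lifts have $\Theta(n)$ variables and bounded degree. A streaming algorithm for the gap problem gives a protocol that distinguishes them with advantage $1/3-o(1)$. It must therefore use $\Omega(n^\theta)$ space. Other numbers of variables are handled by padding. ∎

## 6. Max-$k$AND: proof of Theorem 2

Variables take values $\pm1$, and a clause demands a value for each of its $k$ variables.

### 6.1 The lower bound

We build instances in which the future occurrences of a variable say nothing about whether its current literal is true. The degrees are spread over many scales to achieve this.

**Lemma 13.** Let $\mathcal D_N$ be a distribution on $\{0,1\}^k$ whose coordinates all have mean $p\in(1/2,1)$. Put
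$$g(A)=\mathbb E_{y\sim\mathcal D_N}\,A^{|y|}(1-A)^{k-|y|}.$$
Then $(p,\max_{[0,1]}g)$ is $1$-hard.

*Proof.* Let $\mathcal D_Y$ be $1^k$ with probability $p$, and $0^k$ otherwise. We build a template from each $\mathcal D\in\{\mathcal D_Y,\mathcal D_N\}$.

Put $r=p/(1-p)$. Let $u_0=1$, $u_1=r$, and $u_\ell=r^\ell-r^{\ell-2}$ for $\ell\ge2$. Let $\lambda_a$ be the distribution giving probability $u_\ell/r^a$ to each $\ell\le a$ with $\ell\equiv a\pmod 2$. Then
$$p\lambda_a(\ell)+(1-p)\lambda_{a-1}(\ell)=\frac{u_\ell\,\mathbf 1[\ell\le a]}{r^a+r^{a-1}}.\tag{9}$$

Fix a large $R$. The times are the strings in $[R]^R$, in lexicographic order. The types are the triples $(w,s,\ell)$, where $w$ is a string of length less than $R$, $s=\pm1$, and $0\le\ell\le R$. Let $\pi(w,s,\ell)$ be proportional to $u_\ell$.

To draw a clause, choose a uniform time $h$ and $y\sim\mathcal D$. Then, independently for each position $i$:

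1. Choose $\kappa\in[R]$ and $s=\pm1$ uniformly, and put $a=h_\kappa$.
2. Draw $\ell\sim\lambda_a$ if $y_i=1$, and $\ell\sim\lambda_{a-1}$ if $y_i=0$.
3. Use the type $(h_{<\kappa},s,\ell)$, and demand the value $s(-1)^a$.

**Values.** The assignment $(w,s,\ell)\mapsto s(-1)^\ell$ satisfies literal $i$ exactly when $y_i=1$. Hence $\mathrm{val}(\mathsf Y)\ge p$.

Now fix any fractional assignment. Let $A(w,a)$ be the probability that it gives $(w,s,\ell)$ the value $s(-1)^\ell$, for uniform $s$ and $\ell\sim\lambda_a$. Put
$$A_h=\frac1R\sum_\kappa A(h_{<\kappa},h_\kappa),\qquad A'_h=\frac1R\sum_\kappa A(h_{<\kappa},h_\kappa-1).$$
Given $h$ and $y$, the literals are satisfied independently. The probability is $A_h$ if $y_i=1$, and $1-A'_h$ if $y_i=0$.

Given $h_{<\kappa}$, the difference of the two $\kappa$-th summands has mean at most $1/R$ in absolute value, by telescoping. Orthogonality of martingale differences gives $\mathbb E|A_h-A'_h|\le R^{-1}+R^{-1/2}$. Hence $\mathrm{val}(\mathsf N)\le\max g+2kR^{-1/2}$.

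**Densities.** By (9), every degree at time $h$ has the form
$$c(w,s)\,\mathbf 1[\ell\le h_{|w|+1}].$$
The factor $c(w,s)$ does not depend on $\mathcal D$, and it vanishes unless $w$ is a prefix of $h$.

In a tree with one source, every edge but the first has exactly one old vertex, by (1). Process the edges from last to first, summing in (2) over the types of their new vertices. We claim that each edge leaves at its old vertex its degree function, times a constant independent of $\mathcal D$.

Consider an edge of time $h$. By induction, its new vertices carry degree functions of times $h'\ge h$. A type used by this edge has $w$ a prefix of $h$ and $\ell\le h_{|w|+1}$. If $w$ is also a prefix of $h'$, then $\ell\le h'_{|w|+1}$ holds automatically. So these factors depend only on $(w,s)$.

Given the phase, the pairs $(w,s)$ at the new positions are independent of the type at the old position, and their law does not depend on $\mathcal D$. This proves the claim.

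The same argument shows that the first edge leaves a constant independent of $\mathcal D$. So all one-source densities agree in $\mathsf Y$ and $\mathsf N$. ∎

We apply the lemma to the permutation-invariant distributions of [BHP+22].

**Odd $k$.** Let $|y|=(k+1)/2$ always. Then $p=(k+1)/(2k)$, and $g$ is maximized at $A=p$. Thus $\max g/p=(p(1-p))^{(k-1)/2}=\alpha_k^*$.

**Even $k$.** Put $Z=k^2+(k+2)^2$. Let $|y|=k/2$ with probability $(k+2)^2/Z$, and $|y|=k/2+1$ otherwise. Then $p=(k+1)(k+2)/Z$.

With $x=A/(1-A)$, the derivative of $g$ has the sign of
$$\tfrac k2(1-x)\bigl((k+2)^2+k^2x\bigr)+k^2x(1+x).$$
This polynomial is concave, is positive at $0$, and vanishes at $x=(k+2)/k$. So $g$ is maximized at $A=(k+2)/(2k+2)$. There $g/p=2(A(1-A))^{k/2}=\alpha_k^*$.

In both cases $\alpha_1\le\alpha_k^*$. The logarithmic-space algorithm of [BHP+22], together with Theorem 1, gives $\alpha_1\ge\alpha_k^*$.

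### 6.2 Oblivious algorithms without a degree bound

An oblivious algorithm [Sin23] independently sets each variable to $+1$ with a probability $r(w^+,w^-)$. Here $w^\pm$ are the positive and negative weights of the variable, and $r$ is a step function of the bias $(w^+-w^-)/(w^++w^-)$.

Suppose such an algorithm has ratio $\alpha$ on weighted instances. We show that $\alpha_k(\text{Max-}k\text{AND})\ge\alpha$.

For a type, let $w^\pm$ be the sum of its degrees as a positive or negative literal. Put $\bar r(w)=\mathbb E\,r(w+u)$, with $u$ uniform in $[0,\delta]^2$. This function is continuous.

Rounding by $\bar r$ achieves at least $\alpha\,\mathrm{val}(\mathsf M)-2\delta$ on every template $\mathsf M$. To see this, split each type $\xi$ into $k$ variables, and spread each clause evenly over tuples of distinct variables. Give each variable extra positive and negative weights $u\,\pi(\xi)/k$, with independent $u$, using new clauses on otherwise fresh variables. The extra weight is at most $2\delta$. Now apply the guarantee for $r$, and average over the $u$'s.

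On $T$-templates, the value of this rounding is the $\mu$-average of a fixed continuous function of the bounded degrees of the $k$ types in a clause. By the Weierstrass theorem, it is a uniform limit of linear combinations of densities of trees made of one central edge and pendant edges. In such a tree only the central edge makes merges, so there are at most $k$ sources.

Hence a $k$-hard pair satisfies $\beta+\varepsilon\ge\alpha(\gamma-\varepsilon)-2\delta$ for all $\varepsilon,\delta>0$. Theorem 1 completes the proof of Theorem 2. ∎

## 7. Max-DICUT: proof of Theorem 3

Put $K=4t$. Let $G$ be the free product of $K$ groups of order two, with generators $\iota_1,\dots,\iota_K$.

An *object* is a finite probability space $X$ with a measure-preserving action of $G$ and a function $b:X\to\{\pm1\}$. Call it *sparse* if each point is moved by at most $t$ of the generators. For finite $W\subseteq G$, put
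$$m_W(X)=\mathbb E_x\prod_{w\in W}b(wx).$$
This quantity is unchanged by right translation of $W$.

**Lemma 14.** The functions $m_W$, taken over distinct translation classes with $|W|\le t$, are linearly independent on sparse objects.

*Proof.* Suppose there is a nontrivial finite relation. Since $m_\emptyset=1$, some nonempty set occurs in it.

Consider the Cayley tree of $G$, with edges $\{g,\iota_jg\}$. Among the sets in the relation, choose $W$ whose convex hull $X$ in this tree has the most vertices.

Give $X$ the uniform measure. Let $\iota_j$ move a point to its $j$-neighbour if that neighbour is in $X$, and fix the point otherwise. The tree $X$ has at most $t$ leaves, so its degrees are at most $t$. The object is therefore sparse for every $b$.

View the relation as a multilinear polynomial identity in $b\in\{\pm1\}^X$. The monomial $\prod_{w\in W}b(w)$ has a positive coefficient in $m_W$.

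Suppose it also occurs in $m_{W'}$, for some $W'$ in the relation, through the term of a point $x$. Translate $W'$ so that its hull contains the identity. The map $g\mapsto g\cdot x$ sends adjacent vertices of this hull to adjacent or equal vertices of $X$. Its image is connected and contains $W$, so it is all of $X$.

By the maximality of $X$, the map is a bijection. So it collapses no edge, and it equals right multiplication by $x$. Hence $W'$ is a translate of $W$. The monomial cannot cancel, which is a contradiction. ∎

**The template of an object.** Fix $\eta\in(0,1)$. The types are $X\times\{1,2\}$, with the product measure. There are two kinds of directed edges, and we divide their weights by $1+\eta$ to obtain $\mu$.

* At time $1$, with total weight $\eta$: draw $x$, and join $(x,1)$ to $(x,2)$. Direct the edge forwards if $b(x)=1$, and backwards otherwise.
* At time $j+1$, for $j\in[K]$, with total weight $1/K$: draw a type $(x,i)$, and add the edge $(x,i)\to(\iota_jx,i)$.

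This is a $(K+1)$-template.

Let $\tau$ have at most $t$ sources. In a nonzero term of (2), the type $(x,i)$ of a root vertex determines all the other types. The first coordinate at a vertex $y$ is $g_yx$, where $g_y$ is the word read along the path to $y$.

So $d(\tau)$ is a constant, independent of the object, times the probability that $b$ takes the required sign at each time-$1$ edge.

The word $g_y$ is constant on each connected cluster of time-$1$ edges. Each cluster contains a source, so there are at most $t$ clusters. Put the root in a cluster, if there is one.

A path in $\tau$ has at most $t$ sources, so it splits into at most $2t$ runs that are monotone in time. Each run reduces to a word of length at most $K$.

Hence $d(\tau)$ is a fixed linear combination of the $m_W$ for which $|W|\le t$ and all words in $W$ have length at most $2tK$. This is one finite family of functions, independent of $\tau$ and $\eta$.

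**Matching the moments.** Let $X_*=\{\pm1\}$ be the object with $\iota_jx=-x$ and $b(x)=x$. By Lemma 14, there are sparse objects $X_i$ and real numbers $c_i$ such that
$$m_W(X_*)=\sum_ic_i\,m_W(X_i)$$
throughout this finite family. Taking $W=\emptyset$ gives $\sum_i c_i=1$. Put $\rho=1/\sum_{c_i>0}c_i\in(0,1]$.

Let $\tilde X_i=X_i\times\{\pm1\}$ be the double cover, with $\iota_j(x,s)=(\iota_jx,-s)$ and $b(x,s)=b(x)$. It has the same moments as $X_i$.

Let $\mathsf Y$ and $\mathsf N$ be the templates of the weighted disjoint unions
$$\rho X_*+\sum_{c_i<0}\rho|c_i|\tilde X_i\qquad\text{and}\qquad\sum_{c_i>0}\rho c_iX_i.$$
They have equal densities on all trees with at most $t$ sources.

**The value of $\mathsf Y$.** The template of each $\tilde X_i$ is bipartite, so half its weight can be cut. For $X_*$, put $(1,1)$ and $(-1,2)$ on the source side. This cuts all the time-$1$ edges and half of the others. Therefore
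$$\mathrm{val}(\mathsf Y)\ge\frac12+\frac{\rho\eta}{2(1+\eta)}.$$

**The value of $\mathsf N$.** Encode a fractional assignment by a function $y$ with values in $[-1,1]$. An edge $u\to v$ is then cut with probability $(1+y_u)(1-y_v)/4$. Let $z=\|y\|_{L^2(\pi)}\le1$.

At times after $1$, the linear terms cancel. Each type is fixed by at least $3t$ generators and moved by at most $t$. Using $y_uy_v\ge-(y_u^2+y_v^2)/2$ on moved pairs, we get $\mathbb E\,y_uy_v\ge z^2/2$. So these edges contribute at most $(1-z^2/2)/4$.

The time-$1$ edges contribute at most $\eta(1+2z+z^2)/4\le\eta(1+3z)/4$. Since $3\eta z-z^2/2\le9\eta^2/2$,
$$\mathrm{val}(\mathsf N)\le\frac14+\frac{9\eta^2}{8(1+\eta)}.$$

Taking $\eta=\rho/9$ gives $\mathrm{val}(\mathsf N)<\mathrm{val}(\mathsf Y)/2$. Hence $\alpha_t(\text{Max-DICUT})<1/2$. ∎
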